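# A short proof of Kawamata–Viehweg vanishing on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly and Peternell showed that $H^q(X,K_X+L)=0$ for $q\ge\dim X-1$ when $L$ is a nef line bundle with $L^2\neq0$ on a normal compact Kähler space $X$. We give a short proof in which all metrics and forms are smooth. It alternates between solving an Aubin–Yau equation and taking a harmonic representative. On a compact Kähler manifold the same argument gives the vanishing in the whole expected range $q>\dim X-\nu(L)$.

## §0. Introduction

The purpose of this note is to give a simple proof of the following result of Demailly and Peternell [DP03, Theorem 0.1].

**0.1 Theorem.** *If $L$ is a nef line bundle with $L^2\ne0$ on an $n$-dimensional normal compact Kähler space $X$, then*
$$H^q(X,K_X+L)=0\qquad\text{for } q\ge n-1.$$

Write $\nu(L)=\max\{k : c_1(L)^k\neq 0\}$ for the numerical dimension. The value $2$ plays no special role in our argument, and Theorem 0.1 will follow by desingularization from

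**0.2 Theorem.** *If $L$ is a nef line bundle on an $n$-dimensional compact Kähler manifold $X$, then*
$$H^q(X,K_X+L)=0\qquad\text{for } q>n-\nu(L).$$

For projective $X$ this is the theorem of Kawamata and Viehweg [Ka82, Vi82]. The Kähler case is stated as an expectation in [DP03], and we know of no earlier proof of it. The related results of [Ec03], [Ca14], [Wu20b] and [MQZ26] involve multiplier ideals or additional hypotheses.

The proof of Theorem 0.1 in [DP03] has two parts. The first shows that the map $H^q(X,(K_X+L)\otimes\mathcal I_+(h))\to H^q(X,K_X+L)$ is zero for a positively curved singular metric $h$. It uses the Calabi–Yau theorem, regularization of currents and $L^2$ estimates for singular metrics. The second part studies the divisorial component of the multiplier ideal. It uses Siu's decomposition, Păun's nefness criterion, Hodge index inequalities, intersection theory of currents and the Albanese map. The proof below needs no singular metrics or multiplier ideals, and the second part disappears entirely.

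The method is as follows. Let $u$ represent a class in the dual group $H^{n-q}(X,-L)$. We solve a Monge–Ampère equation with density essentially $|u|^2$, so that the curvature of $L$ is concentrated where $u$ has its mass. For the new metric, in which $\|u\|\le1$, the Bochner formula shows that the harmonic representative has norm at most $1/2$ (§2). We then repeat the construction with the harmonic representative in place of $u$. The Monge–Ampère energy compares the successive metrics and shows that the representatives tend to $0$ in $L^1$. Hence the class is zero (§3).

Several ingredients come from earlier work. Mourougane [Mo98] and Boucksom [Bo02] combined Monge–Ampère equations with the Bochner formula to prove the vanishing of $H^0(X,\Omega^p_X\otimes L^{-1})$ for $p<\nu(L)$; see also [Wu20a]. The closest precedent is [LMPQZ26, §3], where an equation of the same shape as our (3.2) is solved for a fixed holomorphic form. The device of giving the Monge–Ampère potential a small weight $\delta$, so that uniform integrability applies, is taken from [DP03]. So are the bound on the product of the largest eigenvalues and the reduction to the smooth case. Monotonicity of an energy along a sequence of Monge–Ampère equations is familiar from the Ricci iteration [Ru08]. What we add is the halving estimate 2.5 and its iteration. They deal with the fact that a harmonic form, unlike a holomorphic one, changes with the metric.

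## §1. Preliminaries

**1.1 Notation.** All spaces are connected. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and denote by $\Theta_h$ the Chern form of a smooth metric $h$ on $L$, so that $\Theta_{he^{-\varphi}}=\Theta_h+dd^c\varphi$.

On a compact Kähler manifold, $L$ is nef if $c_1(L)$ is a limit of Kähler classes. A normal compact Kähler space $X$ has a desingularization $\pi:Y\to X$ with $Y$ Kähler, obtained by blowing up over the singular locus. As in [DP03], the hypotheses of Theorem 0.1 mean that $\pi^*L$ is nef and $c_1(\pi^*L)^2\ne0$; see also Remark 4.1. The sheaf $K_X$ is the reflexive extension of the canonical bundle of $X_{\rm reg}$.

Until the end of §3, $(X,\omega)$ is a compact Kähler manifold of dimension $n$. Apart from Hodge theory and Serre duality, the proof of Theorem 0.2 uses two classical results.

**1.2 Theorem** (Aubin [Au78], Yau [Ya78]). *Let $\alpha$ be a Kähler form, $F$ a smooth positive function and $\delta>0$. There is a smooth real function $\psi$ such that*
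$$\alpha+dd^c\psi>0,\qquad(\alpha+dd^c\psi)^n=Fe^{\delta\psi}\omega^n.$$

**1.3 Theorem** (Hörmander, Tian; see [Ti87, Proposition 2.1]). *For every $A>0$ there are $\delta\in(0,1]$ and $C_0>0$ such that*
$$\int_Xe^{-\delta\varphi}\,\omega^n\le C_0\,e^{-\delta\sup\varphi}$$
*for all smooth real functions $\varphi$ with $A\omega+dd^c\varphi\ge0$.*

The next two lemmas are also standard, and we recall their proofs.

**1.4 Lemma.** *Let $h$ be a smooth metric on $L$, and let $\gamma_1\le\dots\le\gamma_n$ be the eigenvalues of $\Theta_h$ with respect to $\omega$. Every $\bar\partial$-harmonic $(0,n-q)$-form $w$ with values in $(-L,h^{-1})$ satisfies*
$$\int_X(\gamma_1+\dots+\gamma_q)\,|w|^2\,\omega^n\le0 .$$

*Proof.* On $-L$ the Bochner–Kodaira–Nakano identity reads $\Delta''=\Delta'-2\pi[\Theta_h,\Lambda]$; see [De12, Chapters VI and VII]. Write $w=\sum_{|K|=n-q}w_K\,d\bar z_K$ at a point, in an orthonormal frame diagonalizing $\Theta_h$. Then
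$$-\langle[\Theta_h,\Lambda]w,w\rangle=\sum_K\Big(\sum_{j\notin K}\gamma_j\Big)|w_K|^2\ge(\gamma_1+\dots+\gamma_q)|w|^2 .$$
Integrate, and use $\Delta''w=0$ and $\Delta'\ge0$. ∎

For a Kähler form $\alpha$, put
$$V=\int_X\alpha^n,\qquad \alpha_\psi=\alpha+dd^c\psi,\qquad \mathcal H=\{\psi\in C^\infty(X,\mathbb R):\alpha_\psi>0\}.$$
The Monge–Ampère (or Aubin–Mabuchi) energy of $\psi\in\mathcal H$ is
$$E(\psi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\psi\;\alpha_\psi^j\wedge\alpha^{n-j}.$$

**1.5 Lemma.** *For $\varphi,\psi\in\mathcal H$ we have $E(\psi+1)=E(\psi)+1$, $E(\psi)\le\sup\psi$, and*
$$E(\psi)-E(\varphi)\ge\frac1V\int_X(\psi-\varphi)\,\alpha_\psi^n .$$

*Proof.* The first two assertions hold because each $\alpha_\psi^j\wedge\alpha^{n-j}$ is a positive measure of mass $V$. For the third, put $g=\psi-\varphi$, $\alpha_t=\alpha_{\varphi+tg}$ and $f(t)=E(\varphi+tg)$ for $0\le t\le 1$. Integration by parts gives
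$$f'(t)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xg\,\Big((j+1)\,\alpha_t^j\wedge\alpha^{n-j}-j\,\alpha_t^{j-1}\wedge\alpha^{n-j+1}\Big)=\frac1V\int_Xg\,\alpha_t^n,$$
$$f''(t)=-\frac n{2\pi V}\int_X i\,\partial g\wedge\bar\partial g\wedge\alpha_t^{n-1}\le0 .$$
Hence $f(1)-f(0)\ge f'(1)$. ∎

## §2. An inequality for harmonic representatives

**2.1 The setup.** Let $L$ be nef, $\nu=\nu(L)$, and $n-\nu<q\le n$. Consider the intersection numbers
$$c=L^\nu\cdot\omega^{n-\nu},\qquad M=\binom nq\,(L+\omega)^{n-q}\cdot\omega^q .$$
All the numbers $L^k\cdot\omega^{n-k}$ are nonnegative, since $L$ is nef. Moreover $c>0$. Indeed, take Kähler forms whose classes tend to $c_1(L)$. The masses of their $\nu$-th powers tend to $c$. If $c$ were zero, these positive forms would tend weakly to $0$, and $c_1(L)^\nu$ would vanish.

We make three choices, in this order, and keep them until the end of §3.

(a) Take a smooth metric $h_0$ on $L$ and $A>0$ with $\Theta_{h_0}+\omega\le A\omega$. Let $\delta\in(0,1]$ be given by Theorem 1.3.

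(b) Take $\varepsilon\in(0,1]$ so small that $(16q/\delta)^qM\varepsilon\le c/16$, and put $\tau=16q\varepsilon/\delta$.

(c) The class $c_1(L)+\varepsilon\{\omega\}$ is Kähler. Take a smooth metric $h=h_0e^{-\rho}$ such that
$$\alpha:=\Theta_h+\varepsilon\omega>0 .$$

From now on $V$, $\mathcal H$ and $E$ refer to this form $\alpha$. Since $n-\nu\le q-1$, we have $V=(L+\varepsilon\omega)^n\ge c\,\varepsilon^{n-\nu}\ge c\,\varepsilon^{q-1}$. Thus (b) gives
$$\tau^qM\le V/16. \tag{2.2}$$
For $\psi\in\mathcal H$ we have $A\omega+dd^c(\rho+\psi)\ge\alpha_\psi>0$. As $\rho$ is bounded, Theorem 1.3 provides a constant $C$ such that
$$\int_Xe^{-\delta\psi}\,\omega^n\le C\,e^{-\delta\sup\psi}\qquad\text{for all }\psi\in\mathcal H. \tag{2.3}$$
To $\psi\in\mathcal H$ we attach the metric $he^{-\delta\psi}$ on $L$. Its Chern form satisfies
$$\Theta_{he^{-\delta\psi}}=(1-\delta)\alpha+\delta\alpha_\psi-\varepsilon\omega\ \ge\ \delta\alpha_\psi-\varepsilon\omega . \tag{2.4}$$
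For a form $u$ with values in $-L$, let $|u|$ be the pointwise norm given by the fixed metrics $\omega$ and $h^{-1}$. The $L^2$ norm for the metric $h^{-1}e^{\delta\psi}$ is then
$$\|u\|_\psi^2=\int_X|u|^2e^{\delta\psi}\,\omega^n .$$

**2.5 Proposition.** *Let $u$ be a smooth $\bar\partial$-closed $(0,n-q)$-form with values in $-L$. Suppose that $\psi\in\mathcal H$ satisfies*
$$|u|^2e^{\delta\psi}\,\omega^n\le V^{-1}\alpha_\psi^n$$
*at every point. Let $w$ be the harmonic representative of the class of $u$ for the metrics $\omega$ and $h^{-1}e^{\delta\psi}$. Then $\|w\|_\psi\le1/2$.*

*Proof.* Integrating the hypothesis gives $\|u\|_\psi\le1$. Let $0<\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\alpha_\psi$ with respect to $\omega$, and let
$$S=\{x\in X:\lambda_q(x)\le\tau\}.$$
We show that $u$ has little mass on $S$, and that $w$ has little mass outside $S$.

On $S$ we have
$$\alpha_\psi^n=\lambda_1\cdots\lambda_n\,\omega^n\le\tau^q\,\lambda_{q+1}\cdots\lambda_n\,\omega^n\le\tau^q\binom nq\,\alpha_\psi^{n-q}\wedge\omega^q .$$
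The integral of the last form over $X$ equals $\tau^q\binom nq(L+\varepsilon\omega)^{n-q}\cdot\omega^q$, which is at most $\tau^qM$. By the hypothesis and (2.2),
$$\int_S|u|^2e^{\delta\psi}\,\omega^n\le\frac{\tau^qM}V\le\frac1{16}. \tag{2.6}$$

By (2.4) and the minimax principle, the sum of the $q$ smallest eigenvalues of $\Theta_{he^{-\delta\psi}}$ is at least $\delta\lambda_q-q\varepsilon$. Lemma 1.4, applied to this metric, gives
$$\delta\int_X\lambda_q\,|w|^2e^{\delta\psi}\,\omega^n\le q\varepsilon\,\|w\|_\psi^2 .$$
Since $\lambda_q$ is positive everywhere and exceeds $\tau$ outside $S$, it follows that
$$\int_{X\setminus S}|w|^2e^{\delta\psi}\,\omega^n\le\frac{q\varepsilon}{\delta\tau}\,\|w\|_\psi^2=\frac1{16}\,\|w\|_\psi^2. \tag{2.7}$$

The form $u-w$ is $\bar\partial$-exact, hence orthogonal to $w$. Apply the Cauchy–Schwarz inequality separately on $S$ and on $X\setminus S$. By (2.6) and (2.7),
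$$\|w\|_\psi^2=\int_X\langle u,w\rangle\,e^{\delta\psi}\,\omega^n\le\frac14\,\|w\|_\psi+\|u\|_\psi\cdot\frac14\,\|w\|_\psi\le\frac12\,\|w\|_\psi .$$
This proves the proposition. ∎

## §3. Vanishing on compact Kähler manifolds

We keep the setup 2.1 and fix a class $\xi\in H^{n-q}(X,-L)$. Call a pair $(u,\varphi)$ *admissible* if $u$ is a smooth Dolbeault representative of $\xi$, $\varphi\in\mathcal H$, and $\|u\|_\varphi<1$. Such pairs exist: take any representative $u$ and let $\varphi$ be a sufficiently negative constant.

**3.1 Proposition.** *For every admissible pair $(u,\varphi)$ there is an admissible pair $(u',\varphi')$ with $E(\varphi')\ge E(\varphi)+1$.*

*Proof.* Since $\|u\|_\varphi<1$, there is a constant $\eta>0$ with
$$\int_X(|u|^2+\eta)\,e^{\delta\varphi}\,\omega^n=1 .$$
By Theorem 1.2 there is $\psi\in\mathcal H$ such that
$$V^{-1}\alpha_\psi^n=(|u|^2+\eta)\,e^{\delta\psi}\,\omega^n. \tag{3.2}$$
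Lemma 1.5 and the inequality $x\ge1-e^{-x}$ give
$$\delta\big(E(\psi)-E(\varphi)\big)\ge\frac1V\int_X\big(1-e^{\delta(\varphi-\psi)}\big)\,\alpha_\psi^n=1-\int_X(|u|^2+\eta)\,e^{\delta\varphi}\,\omega^n=0 .$$
Put $\varphi'=\psi+1$, so that $E(\varphi')\ge E(\varphi)+1$. Let $u'$ be the harmonic representative of $\xi$ for the metric $h^{-1}e^{\delta\psi}$. By (3.2), Proposition 2.5 applies to $u$ and $\psi$. Therefore
$$\|u'\|^2_{\varphi'}=e^\delta\,\|u'\|_\psi^2\le e/4<1,$$
and $(u',\varphi')$ is admissible. ∎

*Proof of Theorem 0.2.* We may assume $n-\nu<q\le n$. By Serre duality it suffices to show that every class $\xi$ as above is zero.

Proposition 3.1 yields admissible pairs $(u_k,\varphi_k)$ with $E(\varphi_k)\to+\infty$. Then $\sup\varphi_k\to+\infty$ by Lemma 1.5. The Cauchy–Schwarz inequality and (2.3) give
$$\Big(\int_X|u_k|\,\omega^n\Big)^2\le\|u_k\|_{\varphi_k}^2\int_Xe^{-\delta\varphi_k}\,\omega^n\le C\,e^{-\delta\sup\varphi_k}\longrightarrow0 .$$
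Let $\beta$ be a smooth $\bar\partial$-closed $(n,q)$-form with values in $L$. The Serre pairing of $\xi$ with the class of $\beta$ equals $\int_Xu_k\wedge\beta$ for every $k$. These integrals tend to $0$, so the pairing is zero. As the Serre pairing is nondegenerate, $\xi=0$. ∎

## §4. Vanishing on normal Kähler spaces

It remains to pass to singular spaces, which is done as in [DP03].

*Proof of Theorem 0.1.* Let $\pi:Y\to X$ be a Kähler desingularization as in 1.1, and let $q\ge n-1$. The bundle $\pi^*L$ is nef and $\nu(\pi^*L)\ge2$. The Grauert–Riemenschneider theorem ([GR70]; see [Ta85] for complex spaces) states that $R^j\pi_*K_Y=0$ for $j>0$. The Leray spectral sequence, the projection formula and Theorem 0.2 therefore give
$$H^q(X,\pi_*K_Y\otimes L)=H^q(Y,K_Y+\pi^*L)=0 .$$
The sheaf $\pi_*K_Y$ is torsion free and agrees with $K_X$ on $X_{\rm reg}$. So there is an exact sequence
$$0\longrightarrow\pi_*K_Y\otimes L\longrightarrow K_X\otimes L\longrightarrow Q\longrightarrow0$$
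with $Q$ coherent and supported in ${\rm Sing}\,X$. Since $X$ is normal, this set has dimension at most $n-2$, whence $H^q(X,Q)=0$. The long exact sequence now gives $H^q(X,K_X+L)=0$. ∎

**4.1 Remark.** For singular $X$ one could also read the hypothesis $L^2\neq0$ in $H^4(X,\mathbb R)$. This condition is equivalent to $c_1(\pi^*L)^2\neq0$, so the theorem holds under that reading as well.

To see this, recall that $H^4(X)$ carries a mixed Hodge structure ([De74]; see [Fu80] for the Kähler case). It is computed on a simplicial resolution $X_\bullet$ by compact Kähler manifolds with $X_0=Y$. One has $W_3=\ker\pi^*$, and $F^p$ is the image of $\mathbb H^4(X_\bullet,\Omega^{\ge p})$. Through the map $d\log$, the class $c_1(L)$ comes from $\mathbb H^2(X_\bullet,\Omega^{\ge1})$. Hence the real class $c_1(L)^2$ lies in $F^2\cap\overline{F^2}$. This subspace meets $W_3$ only in $0$, because $F^2\cap\overline{F^2}=0$ in any pure Hodge structure of weight at most $3$. Thus $\pi^*c_1(L)^2=0$ implies $c_1(L)^2=0$, and the converse is clear.

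## References

[Au78] Aubin, T.: *Équations du type Monge-Ampère sur les variétés kählériennes compactes;* Bull. Sci. Math. **102** (1978) 63–95.

[Bo02] Boucksom, S.: *Cônes positifs des variétés complexes compactes;* Thèse, Université de Grenoble I (2002).

[Ca14] Cao, J.: *Numerical dimension and a Kawamata–Viehweg–Nadel-type vanishing theorem on compact Kähler manifolds;* Compos. Math. **150** (2014) 1869–1902.

[De74] Deligne, P.: *Théorie de Hodge III;* Publ. Math. IHÉS **44** (1974) 5–77.

[De12] Demailly, J.-P.: *Complex analytic and differential geometry;* online book, Institut Fourier (2012).

[DP03] Demailly, J.-P.; Peternell, Th.: *A Kawamata-Viehweg vanishing theorem on compact Kähler manifolds;* J. Differential Geom. **63** (2003) 231–277.

[Ec03] Eckl, T.: *A weak Kawamata-Viehweg vanishing theorem;* arXiv:math/0307023.

[Fu80] Fujiki, A.: *Duality of mixed Hodge structures of algebraic varieties;* Publ. RIMS **16** (1980) 635–667.

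[GR70] Grauert, H.; Riemenschneider, O.: *Verschwindungssätze für analytische Kohomologiegruppen auf komplexen Räumen;* Invent. Math. **11** (1970) 263–292.

[Ka82] Kawamata, Y.: *A generalization of Kodaira-Ramanujam's vanishing theorem;* Math. Ann. **261** (1982) 43–46.

[LMPQZ26] Li, Z.; Meng, X.; Pang, K.; Qing, C.; Zhou, X.: *A logarithmic Bogomolov–Sommese vanishing theorem on compact Kähler manifolds;* arXiv:2609.01965.

[Mo98] Mourougane, Ch.: *Versions kählériennes du théorème d'annulation de Bogomolov;* Collect. Math. **49** (1998) 433–445.

[MQZ26] Meng, X.; Qing, C.; Zhou, X.: *Vanishing theorems for pseudo-effective line bundles;* arXiv:2602.13821.

[Ru08] Rubinstein, Y. A.: *Some discretizations of geometric evolution equations and the Ricci iteration on the space of Kähler metrics;* Adv. Math. **218** (2008) 1526–1565.

[Ta85] Takegoshi, K.: *Relative vanishing theorems in analytic spaces;* Duke Math. J. **52** (1985) 273–279.

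[Ti87] Tian, G.: *On Kähler-Einstein metrics on certain Kähler manifolds with $C_1(M)>0$;* Invent. Math. **89** (1987) 225–246.

[Vi82] Viehweg, E.: *Vanishing theorems;* J. Reine Angew. Math. **335** (1982) 1–8.

[Wu20a] Wu, X.: *On a vanishing theorem due to Bogomolov;* arXiv:2011.13751.

[Wu20b] Wu, X.: *Remark on nefness in higher codimension;* arXiv:2011.14896.

[Ya78] Yau, S.-T.: *On the Ricci curvature of a compact Kähler manifold and the complex Monge-Ampère equation I;* Comm. Pure Appl. Math. **31** (1978) 339–411.
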